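\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

{\theoremstyle{definition}\newtheorem{definition}{Definition}[section]}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\actson}{\curvearrowright}

\begin{document}

\begin{center}
{\LARGE\bf The measurable von Neumann-Day problem\vspace{0.5ex}\\ for equivalence relations with spectral gap}
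\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
We construct a strongly ergodic II$_1$ equivalence relation whose von Neumann algebra is a full factor and that contains no free action of $\F_2$. We also prove that no countable list of nonamenable groups or equivalence relations can replace $\F_2$ in the measurable von Neumann-Day problem. Both results follow from the construction of continuum many equivalence relations with a uniform spectral gap, no two of which have a nonamenable subrelation in common.
\end{abstract}

\section{Introduction}

A nonamenable group need not contain the free group $\F_2$ \cite{Ols80}, but it does so in a measurable sense. Gaboriau and Lyons \cite{GL09} found a free action of $\F_2$ inside the orbits of a Bernoulli action of every nonamenable group. Bowen, Hoff and Ioana \cite{BHI18} did the same for the Bernoulli extension of every ergodic, nonamenable, probability measure preserving (pmp) equivalence relation. Berendschot and Vaes \cite{BV22} gave explicit measure equivalence embeddings of $\F_2$ into all nonamenable groups and of $L(\F_2)$ into all nonamenable II$_1$ factors.

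Each of these theorems uses an auxiliary probability space or von Neumann algebra. The measurable von Neumann-Day problem asks whether a nonamenable pmp equivalence relation itself contains a free action of $\F_2$, see \cite[Problem 28.14]{KM04}, \cite{GL09} and \cite[Remark 1.2]{BHI18}. Jiang and Wu \cite{JW26} recently answered this problem, and its analogue for II$_1$ factors, in the negative. They use Thompson's group $F$, whose nonamenability was proven in \cite{OAI26}.

Two basic questions remain. The first concerns spectral gap. The argument of \cite{JW26} rests on the commuting subgroups of $F$. Their factor is McDuff and, as they point out, it does not address Popa's question for factors without property Gamma. Their equivalence relation comes from a generalized Bernoulli action over an amenable $F$-set, so it is not strongly ergodic. One could therefore hope that the absence of central sequences forces a free action of $\F_2$. The second question is whether the problem can be repaired by adding a few more examples to $\F_2$, such as the one of \cite{JW26}.

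Our first theorem shows that both questions have a negative answer for equivalence relations. We say that a pmp equivalence relation $\cS$ on $(A,\nu)$ \emph{embeds} into a pmp equivalence relation $\cR$ on $(X,\mu)$ if, after discarding a null set, there is an injective Borel map $\iota : A \to X$ with $\iota_*\nu \ll \mu$ and $(\iota\times\iota)(\cS) \subset \cR$. In particular, every subrelation of a restriction of $\cR$ to a nonnull set embeds into $\cR$.

\begin{letterthm}\label{thm.A}
Let $(G_n)_{n\in\N}$ be countable nonamenable groups and let $(\cS_n)_{n \in \N}$ be nonamenable countable pmp equivalence relations. There exists an ergodic II$_1$ equivalence relation $\cR$ with the following properties.
\begin{enumerate}
\item $\cR$ is strongly ergodic and $L(\cR)$ is a full factor. In particular, $\cR$ is nonamenable.
\item No orbit equivalence relation of an essentially free pmp action of any $G_n$ embeds into $\cR$.
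\item None of the $\cS_n$ embeds into $\cR$.
\end{enumerate}
\end{letterthm}

Taking $G_1 = \F_2$, we get a strongly ergodic counterexample to the measurable von Neumann-Day problem. All its treeable subrelations are hyperfinite. Indeed, a nonhyperfinite treeable pmp equivalence relation contains a free action of $\F_2$ on a nonnull set, by \cite{Gab00,Hjo06} applied to its ergodic components (see also \cite[Section 6]{JW26}).

The third point says that the nonamenable pmp equivalence relations have no countable basis for embeddability. Conley and Miller \cite{CM17} proved that there is no countable basis for measure reducibility. That result does not apply here, because a reduction does not allow passing to a subrelation.

We deduce Theorem \ref{thm.A} from the following more precise result.

\begin{letterthm}\label{thm.B}
Let $0<\eps<1$. For every large enough $d$, the free group $\F_d=\langle s_1,\ldots,s_d\rangle$ admits ergodic profinite actions on nonatomic probability spaces, indexed by $\al \in \{0,1\}^\N$, whose orbit equivalence relations $\cR_\al$ have the following properties.
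\begin{enumerate}
\item For every $x \in L(\cR_\al)$ of trace zero,
$$\Bigl\| \frac{1}{2d} \sum_{i=1}^d \bigl(u_{s_i} x u_{s_i}^* + u_{s_i}^* x u_{s_i}\bigr) \Bigr\|_2 \leq \eps \, \|x\|_2 \; .$$
\item Every nonamenable countable pmp equivalence relation embeds into $\cR_\al$ for at most one $\al$.
\item For every countable nonamenable group $G$, there is at most one $\al$ such that the orbit equivalence relation of some essentially free pmp action of $G$ embeds into $\cR_\al$.
\end{enumerate}
\end{letterthm}

By \cite{BHI18}, the Bernoulli extensions of the $\cR_\al$ all contain a free action of $\F_2$. So the extension in that theorem cannot be dispensed with, however large the spectral gap.

The actions in Theorem \ref{thm.B} are not claimed to be essentially free, and we do not obtain examples with property~(T). We also do not know whether $L(\cR_\al)$ contains $L(\F_2)$, so we do not settle Popa's question for full factors.

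Each action is the inverse limit of a tower of finite Schreier graphs, in which every graph is an elementary abelian $2$-cover of the previous one. As in \cite{BV22}, we define $1$-cocycles of a free group by choosing their values on the generators at random. Here the values are constant on certain sets of edges, called walls. This allows us to keep a prescribed family of cycles closed at all later levels. In Section \ref{sec.towers}, we prove that enough randomness is left to preserve the spectral gap with summable losses.

At every level, we may either impose new relations or not. New relations force subgroups with polynomially many short generators to have finite orbits. After a long stretch without new relations, the graphs locally look like a right-angled Coxeter group. In Section \ref{sec.overlap}, we show that a common nonamenable subrelation cannot accommodate both phenomena at the same scale. Both theorems are proven in Section \ref{sec.proofs}. The proofs do not use \cite{JW26} or \cite{OAI26}.

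Several ingredients have well-known precedents. Expanders built from signings appear in \cite{BL06}, walls in $\Z/2\Z$-homology covers in \cite{AGS12}, and the passage from walls to right-angled groups in \cite{HW08}. Making all subgroups with few generators finite goes back to Golod \cite{Gol64}. Dense finite subgraphs and their relation to invariant random forests are studied in \cite{GGMT20}.

\section{Preliminaries}

All equivalence relations have countable classes. A pmp equivalence relation is amenable if and only if it is hyperfinite \cite{CFW81}. We call a finite family $(T_\lambda)_{\lambda\in\Sigma}$ of transformations \emph{symmetric} if it is closed under taking inverses, counting multiplicities. Its \emph{Markov operator} is $|\Sigma|^{-1}\sum_\lambda T_\lambda$.

\begin{lemma}\label{lem.gap}
Let $\cS$ be a nonamenable pmp equivalence relation on $(A,\nu)$. There exist a nonnull set $B \subset A$ and a finite symmetric family in the full group of $\cS|_B$ whose Markov operator has norm at most $1/2$ on $\ell^2$ of almost every orbit.
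\end{lemma}

\begin{proof}
Since increasing unions of hyperfinite relations are hyperfinite a.e., $\cS$ contains a bounded degree graph that generates a nonhyperfinite relation. By the isoperimetric characterization of hyperfiniteness in \cite{Kai97}, there is a nonnull set $B$ on which the components of the induced graph have positive isoperimetric constant. After shrinking $B$ to an invariant subset, these constants are bounded away from zero. Write the induced graph as a finite union of Borel matchings and view these as involutions of $B$. By Cheeger's inequality, their Markov operator has norm uniformly less than $1$ on the orbits. Now take the family of all products of a fixed large length.
\end{proof}

We use two further results. First, every finitely generated Coxeter group $C$ has the rapid decay property \cite{CR05}. In particular, there is a constant $c$ such that for every finite set $F\subset C$ of elements of length at most $L$, the left convolution operator on $\ell^2(C)$ satisfies
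\begin{equation}\label{eq.RD}
\|\lambda_C(1_F)\| \leq c\,(1+L)^c\,|F|^{1/2} \; .
\end{equation}
Second, let $\Phi$ be a real function of finitely many independent variables, and assume that changing the $j$-th variable changes $\Phi$ by at most $c_j$. Then McDiarmid's inequality \cite{McD89} says that
\begin{equation}\label{eq.McD}
\Prob(\Phi > \E\Phi + \delta) \leq \exp\Bigl(-2\delta^2 \Big/ \sum_j c_j^2\Bigr) \quad\text{for all $\delta>0$.}
\end{equation}

Throughout, $\Gamma=\F_d$ has free generators $s_1,\ldots,s_d$ and word length $|\cdot|$. We denote by $g_k$ the product of $k$ independent, uniformly distributed elements of $\{s_1^{\pm1},\ldots,s_d^{\pm1}\}$. A finite $\Gamma$-set $X$ is viewed as a graph with $d|X|$ edges, the edge $(i,x)$ joining $x$ to $s_i x$. Every pair $(g,x) \in \Gamma\times X$ determines a path of length $|g|$ from $x$ to $gx$.

\section{Towers of expanders with walls}\label{sec.towers}

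\subsection{Wall systems and their covers}

\begin{definition}
A \emph{wall system} consists of a finite $\Gamma$-set $X$, a partition $\cW$ of its edges into sets called \emph{walls}, and a reflexive, symmetric relation $\sim$ on $\cW$. Its \emph{size} is the least $D$ such that every wall has at most $D$ edges and is related to at most $D$ walls.
\end{definition}

To a wall system, we associate the right-angled Coxeter group
$$C = \langle \, \cW \mid W^2 = 1 \;,\; W_1W_2=W_2W_1 \text{ whenever } W_1 \sim W_2 \,\rangle$$
and the $1$-cocycle $\be : \Gamma\times X \to C$ for which $\be(s_i,x)$ is the wall containing $(i,x)$. So $\be(g,x)$ is the word of walls met by the path of $(g,x)$. Let $b(g,x) \in (\Z/2\Z)^\cW$ be its image in the abelianization. The \emph{weight} of a vector in $(\Z/2\Z)^\cW$ is its number of nonzero coordinates. The weight of $b(g,x)$ is at most $|g|$.

Put $X^{(1)}=X$ and $X^{(2)} = \{(x,y) \in X\times X \mid x \neq y\}$, with the diagonal action. Write $b(g,(x,y)) = b(g,x)+b(g,y)$. A \emph{signing} is a character $\si$ of $(\Z/2\Z)^\cW$, that is, a choice of a sign for every wall. It defines a unitary representation of $\Gamma$ on $\ell^2(X^{(i)})$ by
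$$g \cdot \delta_\om = \si(b(g,\om)) \, \delta_{g\om} \; .$$
Let $P^{(i)}_\si$ be the average of the $2d$ operators $s_j^{\pm 1}$ in this representation and put $P_\si = P_\si^{(1)}\oplus P_\si^{(2)}$. Averaging over all signings gives
\begin{equation}\label{eq.Fourier}
\Prob\bigl(g_k \om = \om' \text{ and } b(g_k,\om)=\xi\bigr) = \E_\si \bigl[ \si(\xi) \, \langle P_\si^k \delta_\om,\delta_{\om'}\rangle \bigr] \; .
\end{equation}

\begin{definition}\label{def.good}
A wall system with $M=d|X|$ edges is \emph{$\rho$-good} if its size is at most $M^{1/4}$ and if a uniformly random signing satisfies
$$\Prob(\|P_\si\| > \rho) \leq \exp(-M^{3/4}) \; .$$
Put $V = (\Z/2\Z)^{\lceil M^{1/2}\rceil}$. A linear map $v : (\Z/2\Z)^\cW \to V$ is \emph{$\rho$-admissible} if
\begin{itemize}
\item[(a)] $\|P_{\chi\circ v}\| \leq \rho$ for every nontrivial character $\chi$ of $V$,
\item[(b)] $v(\xi)\neq 0$ for every nonzero $\xi$ of weight at most $M^{1/3}$.
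\end{itemize}
\end{definition}

Given $v$, define the $\Gamma$-set $X' = X\times V$ by
$$g(x,z) = \bigl(gx , z + v(b(g,x))\bigr) \; .$$
Its edges are the pairs consisting of an edge of $X$ and an element of $V$. For $W\in\cW$, let $B_W \subset V$ be the linear span of the vectors $v(W_1)$ with $W_1\sim W$. The walls of $X'$ are the sets
$$W_z = W \times (z+B_W) \quad\text{with $W \in \cW$ and $z\in V$.}$$
Since $v(W)\in B_W$, a step that starts at $(x,z)$ and lies above an edge of $W$ always runs through $W_z$, in whichever direction the edge is traversed. We consider two relations on these walls.
\begin{itemize}
\item In the \emph{plain cover}, the related pairs are $(W_1)_z \sim (W_2)_z$ with $W_1\sim W_2$ and $z\in V$.
\item In the \emph{closing cover}, we also relate any two walls that are met by a common path in $X'$ of length at most $M^{1/4}$.
\end{itemize}
Here $M$ is the number of edges of $X$, not of $X'$. We denote by $C'$, $\be'$ and $b'$ the objects associated with the cover.

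\subsection{The spectral gap passes to covers}

\begin{proposition}\label{prop.step}
Let $0<\rho_0<1$. There is an $M_*$, independent of $d$, such that the following holds. If $\rho_0\leq\rho\leq1$, every $\rho$-good wall system with $M\geq M_*$ edges has a $\rho$-admissible map. For every such map, the plain cover and the closing cover are $(\rho+7M^{-1/8})$-good.
\end{proposition}

\begin{proof}
All numerical estimates below hold for $M$ large enough in terms of $\rho_0$, using only that $d\leq M$. Put $\delta = M^{-1/8}$ and $M'=M|V|$. Let $D\leq M^{1/4}$ be the size of the given wall system.

For a uniformly random linear map $v$, condition (a) fails with probability at most $|V|\exp(-M^{3/4})$ and condition (b) fails with probability at most $(M+1)^{M^{1/3}}/|V|$. So an admissible map exists. Fix one.

The plain cover has size at most $D2^D$. Counting the edges near a given wall, we see that both covers have size at most
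\begin{equation}\label{eq.size}
D' := D2^D\bigl(1+2(2d)^{M^{1/4}}\bigr) \leq \exp(M^{1/3}) \leq (M')^{1/4} \; .
\end{equation}
It remains to estimate $\|P_{\si'}\|$ for a random signing $\si'$ of $X'$. We first bound its expectation. We then separate localized vectors from flat vectors to get a very small probability of deviation.

\medskip\noindent
{\bf Step 1.} We have $\E \max(\|P_{\si'}\|,\rho) \leq \rho+\delta$.

Take an even $k$ with $M^{2/3}\leq k\leq 2M^{2/3}$. Put $t=\E\Tr P_\si^k$ and $t'=\E\Tr P_{\si'}^k$. Since the given system is $\rho$-good,
$$t \leq M^2\bigl(\rho^k+\exp(-M^{3/4})\bigr) \leq 2M^2\rho^k \; .$$
By \eqref{eq.Fourier}, $t'$ is the sum over $\om' \in (X')^{(1)}\sqcup (X')^{(2)}$ of the probability that $g_k\om'=\om'$ and $b'(g_k,\om')=0$. If $\om'$ projects to a point $\om$ of $X^{(1)}\sqcup X^{(2)}$, this event implies that $g_k\om=\om$ and $b(g_k,\om)=0$. These $\om'$ therefore contribute at most $|V|^2 t$.

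The remaining points are of the form $\om'=((x,z),(x,z+a))$ with $a\neq0$. Put $\cW_a=\{W \mid a\in B_W\}$. We claim that $|\cW_a|\leq D$. For $W\in\cW_a$, write $a=v(\xi)$ with $\xi\neq0$ supported on the walls related to $W$. By (b) and because $2D\leq M^{1/3}$, the vector $\xi$ does not depend on $W$. So all $W\in\cW_a$ are related to one fixed wall in the support of $\xi$, and the claim follows.

If $b'(g,\om')=0$, the vector $b'(g,(x,z))$ is invariant under the involution $W_u\mapsto W_{u+a}$. For $W\notin\cW_a$, this involution has no fixed point among the walls above $W$. The $W$-coordinate of $b(g,x)$ is the sum of the coordinates of $b'(g,(x,z))$ above $W$, so it is zero. Thus $b(g,x)$ is supported in $\cW_a$. We sum \eqref{eq.Fourier} over $x$ and over the at most $2^D$ vectors with this support. Since $P_\si^k \geq 0$, the contribution of each pair $(z,a)$ is at most $2^Dt$.

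Altogether, $\rho^k+t' \leq \rho^k + 2^{D+1}|V|^2t \leq \exp(2M^{1/2})\rho^k$. It follows that
$$\E\max(\|P_{\si'}\|,\rho) \leq (\rho^k+t')^{1/k} \leq \rho\exp(2M^{-1/6}) \leq \rho+\delta \; .$$

For $f\in\ell^2((X')^{(i)})$ and $1\leq j\leq i$, define the \emph{marginal} $f_j\in\ell^2(X')$ by
$$f_j(x) = \Bigl(\sum_{\om \,:\, \om_j=x}|f(\om)|^2\Bigr)^{1/2} \; .$$

\noindent
{\bf Step 2.} If a marginal of $f$ is supported on at most $\delta|V|$ points, then $|\langle P_{\si'}f,f\rangle|\leq(\rho+\delta)\|f\|^2$ for every $\si'$.

Let $P$ be the unsigned Markov operator on $\ell^2(X')$. By the Cauchy-Schwarz inequality, $|\langle P_{\si'}f,f\rangle|\leq\langle Pf_j,f_j\rangle$. The Fourier transform on $V$ identifies
\begin{equation}\label{eq.decomp}
P \cong \bigoplus_{\chi\in\widehat V} P^{(1)}_{\chi\circ v} \; .
\end{equation}
If $f_j$ has at most $\delta|V|$ points in its support, its component at $\chi=1$ has squared norm at most $\delta\|f\|^2$. On the other components, we apply (a).

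\medskip
Put $J=\lceil1/\delta\rceil$ and $K=\delta|V|(2d+1)^{-J}$. Call $h\in\ell^2((X')^{(i)})$ \emph{flat} if $\|h\|\leq1$ and if $h_j(x)^2\leq1/K$ for all $j$ and $x$. Define
$$\Phi(\si') = \max \bigl\{ |\langle P_{\si'}h,h\rangle| - \rho\|h\|^2 \bigm| i \in \{1,2\} ,\ h \in \ell^2((X')^{(i)}) \text{ is flat} \bigr\} \; .$$

\noindent
{\bf Step 3.} We have $\|P_{\si'}\|\leq\rho+5\delta+\Phi(\si')$ for every $\si'$.

Take $f \in \ell^2((X')^{(i)})$ with $\|f\|\leq1$ and fix $j$. The set $U=\{x\mid f_j(x)^2>1/K\}$ has at most $K$ elements. Let $r(\om)$ be the graph distance from $\om_j$ to $U$. Choose $0\leq l<J$ such that the restriction of $f$ to $\{r=l\}\cup\{r=l+1\}$ has squared norm at most $2/J \leq 2\delta$. Write $f=f'+f''$, where $f'$ is the restriction of $f$ to $\{r\leq l\}$. A generator changes $r$ by at most $1$, so $2|\langle P_{\si'}f',f''\rangle|\leq2\delta$. The marginal $f'_j$ is supported on at most $K(2d+1)^J=\delta|V|$ points, while $(f''_j)^2\leq1/K$.

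Apply this to a unit vector $f$ with $j=1$. If $i=2$, apply it once more to the remainder $f''$ with $j=2$. The final remainder $h$ is flat. By Step 2,
$$|\langle P_{\si'}f,f\rangle| \leq (\rho+\delta)(1-\|h\|^2)+|\langle P_{\si'}h,h\rangle|+4\delta \leq \rho+5\delta+\Phi(\si') \; .$$
Since $P_{\si'}$ is self-adjoint, Step 3 follows.

\medskip\noindent
{\bf Step 4.} We have $\Prob(\Phi>2\delta)\leq\exp(-(M')^{3/4})$.

By Step 1, $\E\Phi\leq\delta$. If $h$ is flat, $s \in \{s_1^{\pm 1},\ldots,s_d^{\pm 1}\}$ and $x\in X'$, then
$$\sum_{\om\,:\,\om_j=x}|h(\om)|\,|h(s\om)| \leq h_j(x)\,h_j(sx)\leq 1/K \; .$$
Changing the sign of one wall $W'$ therefore changes $\Phi$ by at most $4|W'|/K$. The squares of these bounds add up to at most $16D'M'/K^2$. Note that $K\geq M'\exp(-M^{1/3})$. Using \eqref{eq.size}, the exponent in \eqref{eq.McD} has absolute value at least
$$\frac{\delta^2K^2}{8D'M'} \geq M'\exp(-4M^{1/3}) \geq (M')^{3/4} \; ,$$
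because $M'\geq2^{M^{1/2}}$. Steps 3 and 4 together prove the proposition.
\end{proof}

\subsection{Towers and full factors}

Fix $0<\eps<1$. Define
$$M_0=d \;,\quad M_{n+1}=2^{\lceil M_n^{1/2}\rceil}M_n \;,\quad \rho_0=\eps/2 \;,\quad \rho_{n+1}=\rho_n+7M_n^{-1/8} \; .$$
Let $X_0$ be a single point. Each of its $d$ edges is a wall, related only to itself. For this system, $P_\si$ is an average of $d$ independent signs. So $\Prob(\|P_\si\|>\rho_0)\leq2\exp(-\rho_0^2d/2)$. From now on, $d$ is so large that $X_0$ is $\rho_0$-good, $d\geq M_*$ and $\rho_n\leq\eps$ for all $n$.

\begin{definition}
A \emph{tower} is a finite or infinite sequence of wall systems $X_0,X_1,\ldots$ in which every $X_{n+1}$ is the plain cover or the closing cover of $X_n$ for a $\rho_n$-admissible map $v_n$. The \emph{height} of a finite tower is the index of its last term.
\end{definition}

By Proposition \ref{prop.step}, every $X_n$ is $\rho_n$-good and has $M_n$ edges. Every finite tower can be continued by any sequence of plain and closing covers. An infinite tower defines a pmp action of $\Gamma$ on $X=\varprojlim X_n$, equipped with the limit $\mu$ of the uniform measures. The measure $\mu$ is nonatomic. We write $x_n\in X_n$ for the projection of a point $x$, and $C_n$, $\be_n$, $b_n$ for the objects associated with $X_n$.

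\begin{proposition}\label{prop.full}
The orbit equivalence relation $\cR$ of every infinite tower satisfies the first statement of Theorem \ref{thm.B}. In particular, $\cR$ is strongly ergodic and $L(\cR)$ is a full II$_1$ factor.
\end{proposition}

\begin{proof}
Under the identification $L^2(L(\cR))=L^2(\cR)$, the operator in question is the Markov operator $\Theta$ of the diagonal action $\Gamma\actson\cR$. The functions supported on the diagonal form a copy of $L^2(X)$. By \eqref{eq.decomp} and admissibility, $\Theta$ has norm at most $\eps$ on $L^2(X)\ominus\C1$.

The complement of the diagonal is the union of the sets
$$Z=\{(x,hx)\mid hx_m\neq x_m\} \quad\text{with $h\in\Gamma$ and $m\in\N$.}$$
Fix one of them. For large $n\geq m$, choose an even $k$ with $M_n^{1/4}\leq k\leq2M_n^{1/4}$. Take $(x,hx)\in Z$ and put $\om=(x_n,hx_n)\in X_n^{(2)}$.

Assume that $|g|\leq k$ and $(gx,ghx)\in Z$. Then $ghx=hgx$. At level $n+1$, this implies that $v_n$ vanishes on $b_n(gh,x_n)+b_n(hg,x_n)$. This vector has weight at most $2k+2|h|\leq M_n^{1/3}$, so it is zero. With $y=gx_n$, the cocycle identity gives
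$$g\om=(y,hy) \quad\text{and}\quad b_n(g,\om)=b_n(h,x_n)+b_n(h,y) \; .$$
We sum \eqref{eq.Fourier} over $y\in X_n$ and integrate over $x$. For large $n$, we get
$$\langle\Theta^k1_Z,1_Z\rangle \leq M_n\,\E\|P_\si\|^k \leq M_n\bigl(\eps^k+\exp(-M_n^{3/4})\bigr) \leq 2M_n\eps^k \; .$$
So every bounded function $f$ supported in $Z$ satisfies $\langle\Theta^kf,f\rangle\leq2M_n\eps^k\|f\|_\infty^2$. Since $M_n^{1/k}\to1$ as $n\to\infty$, the spectral measure of $f$ is supported in $[-\eps,\eps]$. These functions span a dense subspace of $L^2(\cR)\ominus L^2(X)$.
\end{proof}

\section{Towers without a common nonamenable subrelation}\label{sec.overlap}

\subsection{The effect of plain and closing covers}

Let $X'$ be a plain or closing cover of a wall system. The \emph{lift} at $z\in V$ of a word $W_p\cdots W_1$ of walls is the word
$$(W_p)_{z_p}\cdots(W_1)_{z_1} \quad\text{where}\quad z_j=z+v(W_1+\cdots+W_{j-1}) \; .$$
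Recall that $v(W_1)\in B_W$ whenever $W_1\sim W$. So deleting two equal adjacent letters, or swapping two related adjacent letters, has the same effect on the lift. Words that are equal in $C$ thus have lifts that are equal in $C'$. In particular, the lift at $z$ of any word representing $\be(g,x)$ represents $\be'(g,(x,z))$. By induction, every infinite tower satisfies
\begin{equation}\label{eq.null}
gx_n=x_n \ \text{ and }\ \be_n(g,x_n)=1 \quad\Longrightarrow\quad gx=x \qquad (g\in\Gamma ,\ x\in X) \; .
\end{equation}

Put $\kappa(r)=2^{r+r2^r}$.

\begin{lemma}\label{lem.closing}
Consider an infinite tower in which $X_{n+1}$ is a closing cover of $X_n$. Assume that $H\subset\Gamma$ is generated by $r$ elements of length at most $L$ that fix $y\in X_n$, and that $6rL\leq M_n^{1/4}$. Then every $H$-orbit in $\{x\in X\mid x_n=y\}$ has at most $\kappa(r)$ points.
\end{lemma}

\begin{proof}
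The map $a\mapsto v_n(b_n(a,y))$ is a homomorphism from $H$ to an elementary abelian $2$-group. Its kernel $H_0$ has index at most $2^r$ and fixes every point of $X_{n+1}$ above $y$. As coset representatives, we may take products of distinct generators. By Schreier's lemma, $H_0$ is generated by at most $r2^r$ elements of length at most $(2r+1)L\leq3rL$.

Let $a$ be one of these elements or a product of two of them, and let $x_n=y$. Since $|a|\leq M_n^{1/4}$, the walls met by the closed path of $(a,x_{n+1})$ are pairwise related. Hence $\be_{n+1}(a^2,x_{n+1})=\be_{n+1}(a,x_{n+1})^2=1$. By \eqref{eq.null}, $a^2x=x$. So the generators of $H_0$ act on $\{x\mid x_n=y\}$ as commuting transformations of order at most $2$.
\end{proof}

The next lemma is a converse to \eqref{eq.null} in the absence of closing covers.

\begin{lemma}\label{lem.plain}
For all $m,L\in\N$, there is an $n>m$ with the following property. Consider a tower in which $X_{m+1},\ldots,X_n$ are all plain covers. If $|g|\leq L$ and $g$ fixes $x\in X_n$, then $\be_m(g,x_m)=1$.
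\end{lemma}

\begin{proof}
Choose $m_1\geq m$ such that $L+M_l^{1/4}\leq M_l^{1/3}$ for all $l\geq m_1$, and put $n=m_1+L+1$. For a plain cover, the map $W_z\mapsto W$ defines a homomorphism $C'\to C$ that sends $\be'$ to $\be$.

Assume that $\be_m(g,x_m)\neq1$. Then also $\be_{m_1}(g,x_{m_1})\neq1$. Represent this element by a shortest word, of length $p$ with $1\leq p\leq L$. Lift this word successively to the levels $m_1+1,\ldots,n-1$. Because of the above homomorphisms, all these lifts are shortest words.

We claim that the number of distinct letters strictly increases at every lift, as long as it is less than $p$. Distinct letters have distinct lifts. Suppose that $W_p\cdots W_1$ has a repeated letter, and choose $i<j$ with $W_i=W_j$ and $j-i$ minimal. The letters between these two positions are distinct. One of them is not related to $W_i$, because otherwise the word could be shortened. If $W_i$ and $W_j$ had the same lift, we would get
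$$v(W_i+\cdots+W_{j-1}+\xi)=0$$
for a vector $\xi$ supported on the walls related to $W_i$. The vector inside the brackets is nonzero, and at level $l$ its weight is at most $L+M_l^{1/4}$. This contradicts admissibility and proves the claim.

At level $n-1$, all $p$ letters are therefore distinct. So $b_{n-1}(g,x_{n-1})$ has weight $p$ and its image under $v_{n-1}$ is nonzero. This contradicts $gx=x$.
\end{proof}

\subsection{Overlaps}

The following definition records what remains of a common nonamenable subrelation after approximating it at a finite level.

\begin{definition}\label{def.overlap}
Let $(X^0,\mu^0)$ and $(X^1,\mu^1)$ be the limits of two infinite towers and let $Q\in\N$. A \emph{$Q$-overlap} consists of a standard probability space $(A,\nu)$, a finite symmetric family $(T_\lambda)_{\lambda\in\Sigma}$ of measure preserving automorphisms of $A$, and Borel maps $\iota^i:A\to X^i$ for $i\in\{0,1\}$, satisfying the following conditions.
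\begin{enumerate}
\item The Markov operator of $(T_\lambda)$ has norm at most $1/2$ on $\ell^2$ of a.e.\ orbit.
\item Each $\iota^i$ is injective on a.e.\ orbit and satisfies $\iota^i_*\nu\leq Q\mu^i$.
\item There are a set $A_0\subset A$ with $\nu(A_0)\geq0.995$ and maps $c^i:\Sigma\times X^i_Q\to\Gamma$, with values of length at most $Q$, such that
$$\iota^i(T_\lambda x)=c^i\bigl(\lambda,\iota^i(x)_Q\bigr)\cdot\iota^i(x) \quad\text{for all $x\in A_0$, $\lambda\in\Sigma$, $i\in\{0,1\}$.}$$
\end{enumerate}
\end{definition}

A $Q$-overlap is also a $Q'$-overlap for every $Q'\geq Q$.

\begin{proposition}\label{prop.separate}
Let $Q\in\N$. Any two finite towers can be extended to finite towers such that no pair of infinite continuations admits a $Q$-overlap.
\end{proposition}

\begin{proof}
We label the towers by $0$ and $1$. We may assume that tower $1$ has height $m\geq Q$. Let $C$ and $\be$ be the Coxeter group and the cocycle of its top level $X^1_m$. Let $c$ be the constant for $C$ in \eqref{eq.RD}. For $n\in\N$, put
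$$M=M_n \;,\quad r=\lfloor M^{1/8}\rfloor \;,\quad \ell=2\lceil\log_2M\rceil \;,\quad \Delta=M_m^{3/2}\,c\,(1+Q\ell)^c\,r^{1/2} \; .$$
Note that $0.99^\ell\geq0.98\,M^{-0.03}$ and that $0.03<1/16$. So we can fix $n$, larger than $Q$ and than the height of tower $0$, such that
\begin{equation}\label{eq.choice}
12\,r\,Q\ell\leq M^{1/4} \quad\text{and}\quad r\cdot0.99^\ell>2Q\Delta+1 \; .
\end{equation}
Extend tower $0$ to height $n$ in any way and then add a closing cover. Extend tower $1$ by as many plain covers as Lemma \ref{lem.plain} requires for $m$ and $L=2\kappa(r)Q\ell$.

Assume that two infinite continuations admit a $Q$-overlap. After discarding an invariant null set, conditions 1 and 2 hold on every orbit. For $w=(\lambda_1,\ldots,\lambda_\ell)\in\Sigma^\ell$, write $T_w=T_{\lambda_\ell}\circ\cdots\circ T_{\lambda_1}$. Call $(w,x)$ \emph{regular} if the points $x,T_{\lambda_1}x,\ldots,T_wx$ all belong to $A_0$. Multiplying the labels $c^i$ along the path in $X_Q^i$, we get elements $a^i(w,y)\in\Gamma$ of length at most $Q\ell$, defined for all $y\in X^i_Q$, such that
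\begin{equation}\label{eq.labels}
\iota^i(T_wx)=a^i\bigl(w,\iota^i(x)_Q\bigr)\cdot\iota^i(x) \quad\text{whenever $(w,x)$ is regular.}
\end{equation}

Let $P$ be the Markov operator of $(T_\lambda)$ on $L^2(A)$ and let $e$ be the operator of multiplication by $1_{A_0}$. Since $\ell$ is even, we can apply Jensen's inequality to the spectral measure of $ePe$, as in the Blakley-Roy inequality \cite{BR65}. For uniformly distributed $w$, this gives
\begin{equation}\label{eq.Jensen}
\int_A\Prob\bigl((w,x)\text{ is regular}\bigr)\,d\nu(x) = \langle(ePe)^\ell1,1\rangle \geq \langle P1_{A_0},1_{A_0}\rangle^\ell \geq 0.99^\ell \; .
\end{equation}

For $y\in X^0_n$, put $A(y)=\{x\in A\mid\iota^0(x)_n=y\}$. Then $\nu(A(y))\leq Q/|X^0_n|$. Call two words \emph{$y$-equivalent} if they give the same endpoint $a^0(w,y_Q)\,y$. There are at most $M$ equivalence classes. For a tuple $\mathbf w=(w_1,\ldots,w_r)$ of $y$-equivalent words and $x\in A(y)$, put
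$$N(\mathbf w,x)=\bigl|\{T_{w_j}x \mid 1\leq j\leq r \text{ and $(w_j,x)$ is regular}\}\bigr| \; .$$

\noindent
{\bf Claim.} For every such tuple, $\displaystyle\int_{A(y)}N(\mathbf w,x)\,d\nu(x)\leq2Q\Delta/|X^0_n|$.

Write $a_j=a^0(w_j,y_Q)$ and let $y'=a_jy$ be the common endpoint. Consider the simple bipartite graph on the disjoint union $A(y)\sqcup A(y')$ in which $x \in A(y)$ is joined to $T_{w_j}x \in A(y')$ whenever $(w_j,x)$ is regular. Let $\cK$ be a connected component. We use tower $0$ to show that $\cK$ is finite and tower $1$ to show that it is sparse.

The group $H$ generated by the elements $a_1^{-1}a_j$ fixes $y$. By \eqref{eq.choice}, Lemma \ref{lem.closing} applies to $H$. If $\cK$ is not a single vertex, \eqref{eq.labels} shows that $\iota^0$ maps one side of $\cK$ injectively into an $H$-orbit $O$ above $y$, and the other side injectively into $a_1O$. So $|\cK|\leq2\kappa(r)$.

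For every edge of $\cK$, choose an index $j$ that defines it. If $x$ is its endpoint in $A(y)$, label the edge by
$$g=a^1(w_j,\iota^1(x)_Q)\in\Gamma \quad\text{and by}\quad \be(g,\iota^1(x)_m)\in C \; .$$
The labels in $C$ belong to a set $F$ of at most $rM_m$ elements, all of length at most $Q\ell$. Along a simple cycle of $\cK$, the product of the labels in $\Gamma$, inverted on the edges traversed backwards, has length at most $L$ and fixes the image of the base point under $\iota^1$. By Lemma \ref{lem.plain} and the cocycle identity, the corresponding product of labels in $C$ is trivial. We can thus define $\gamma:\cK\to C$ such that $\gamma(x')=u\,\gamma(x)$ for every edge from $x\in A(y)$ to $x'\in A(y')$ with label $u$.

Suppose that two vertices of $\cK$ have the same value of $\gamma$ and the same image in $X^1_m$. Applying \eqref{eq.null} to a path between them, we find that they have the same image in $X^1$. So they are the same point of $A$. Thus $\gamma$ is at most $M_m$-to-one on each side of $\cK$. Let $f,f'\in\ell^2(C)$ count the preimages under $\gamma$ on the two sides. Their squared norms are at most $M_m|\cK|$. By \eqref{eq.RD}, the number of edges of $\cK$ is at most
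$$\langle\lambda_C(1_F)f,f'\rangle \leq c\,(1+Q\ell)^c\,(rM_m)^{1/2}\,M_m\,|\cK|=\Delta\,|\cK| \; .$$
The graph is measure preserving and has finite components. Integrating over the components, its edge measure is at most $\Delta\bigl(\nu(A(y))+\nu(A(y'))\bigr)$. This proves the claim.

\medskip
For each $y$, we now choose $\mathbf w$ at random. First pick a $y$-equivalence class $Y$ with probability $|Y|/|\Sigma|^\ell$, and then pick $w_1,\ldots,w_r$ independently and uniformly in $Y$. Every $w_j$ is uniformly distributed in $\Sigma^\ell$. By the first condition in Definition \ref{def.overlap}, $\Prob(T_wx=x')\leq2^{-\ell}$ for all $x,x'$. So for $i\neq j$,
$$\Prob(T_{w_i}x=T_{w_j}x)=\sum_Y\sum_{x'}\frac{\Prob(w\in Y,\ T_wx=x')^2}{\Prob(w\in Y)} \leq M\,2^{-\ell}\leq M^{-1} \; .$$
The number $N(\mathbf w,x)$ is at least the number of regular $(w_j,x)$ minus the number of such coincidences. Since $r^2\leq M$, we get
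$$\E\,N(\mathbf w,x)\geq r\,\Prob\bigl((w,x)\text{ is regular}\bigr)-1 \; .$$
Integrate over $x\in A(y)$ and sum over $y\in X^0_n$. By \eqref{eq.Jensen} and the claim,
$$r\cdot0.99^\ell-1\leq2Q\Delta \; .$$
This contradicts \eqref{eq.choice}.
\end{proof}

\section{Proof of Theorems \ref{thm.A} and \ref{thm.B}}\label{sec.proofs}

\begin{proof}[Proof of Theorem \ref{thm.B}]
By induction on $Q$, we construct finite towers indexed by $\{0,1\}^Q$, starting from the tower $X_0$. At stage $Q$, take two copies of every tower of the previous stage and extend them to height at least $Q$. Then apply Proposition \ref{prop.separate}, with parameter $Q$, to each pair of these $2^Q$ towers in turn. Its conclusion is preserved under further extensions.

Every $\al\in\{0,1\}^\N$ now determines an infinite tower, with limit $(X^\al,\mu^\al)$ and orbit equivalence relation $\cR_\al$. If $\al\neq\al'$, the two towers have no $Q$-overlap for any large $Q$, and hence for no $Q$ at all.

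1.\ This is Proposition \ref{prop.full}.

2.\ Assume that $\al_0\neq\al_1$ and that a nonamenable relation $\cS$ on $(A,\nu)$ embeds into $\cR_{\al_i}$ through $\iota^i$, for $i\in\{0,1\}$. All relations involved are measure preserving, so the functions $(d\iota^i_*\nu/d\mu^{\al_i})\circ\iota^i$ are $\cS$-invariant. Restrict to an invariant set on which both are bounded and $\cS$ is still nonamenable. Then restrict to the set given by Lemma \ref{lem.gap} and normalize the measure. We get a family $(T_\lambda)$ satisfying the first two conditions in Definition \ref{def.overlap} for all large $Q$.

Since $\iota^i$ is an embedding, there are Borel maps $\tilde c^{\,i}:\Sigma\times X^{\al_i}\to\Gamma$ such that
\begin{equation}\label{eq.cocycles}
\iota^i(T_\lambda x)=\tilde c^{\,i}(\lambda,\iota^i(x))\cdot\iota^i(x) \quad\text{for all $\lambda \in \Sigma$ and a.e.\ $x$.}
\end{equation}
Outside a set of arbitrarily small measure, $\tilde c^{\,i}$ agrees with a map that factors through a finite level of the tower. So the third condition also holds for $Q$ large enough. We have found a $Q$-overlap, which is impossible.

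3.\ Assume that $\al_0\neq\al_1$ and that the orbit equivalence relations of essentially free pmp actions $G\actson(A^i,\nu^i)$ embed into $\cR_{\al_i}$. After restricting to invariant sets, both embeddings have bounded density. Consider the diagonal action of $G$ on $A=A^0\times A^1$. Let $\iota^i$ be the $i$-th coordinate projection followed by the given embedding. By freeness, $\iota^i$ is injective on a.e.\ orbit. By Kesten's theorem, $G$ contains a finite symmetric family whose Markov operator on $\ell^2(G)$ has norm at most $1/2$. Formula \eqref{eq.cocycles} again holds, so we conclude as in 2.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.A}]
Apply Theorem \ref{thm.B} with $\eps=1/2$. Each group $G_n$ and each relation $\cS_n$ excludes at most one value of $\al$. For all but countably many $\al\in\{0,1\}^\N$, the relation $\cR=\cR_\al$ therefore has the required properties.
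\end{proof}

\end{document}
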